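\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Stable SDEs with measurable coefficients]{On uniqueness in law and
Euler approximation for stable SDEs with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An SDE driven by a nondegenerate strictly $\alpha$-stable process in $\R^d$,
$d\ge2$, $\alpha\in(0,2)$, is studied when its matrix coefficient is only
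measurable, bounded and uniformly invertible. If $d=2$ and the noise is
symmetric, the weak solution is shown to be unique in law and to be the limit
in law of Euler approximations. In every other case a coefficient with
finitely many values is constructed for which uniqueness in law fails and the
Euler approximations do not converge in law.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $L$ be an $\R^d$-valued L\'evy process on a filtered probability space
$(\Omega,\mathcal F,(\mathcal F_t)_{t\ge0},\Pb)$, and write
$\E e^{\ii\xi\cdot L_t}=e^{-t\psi(\xi)}$. This paper is about the stochastic
differential equation (SDE)
\begin{equation}\label{sde}
X_t=x_0+\int_0^tb(X_s)\,ds+\int_0^tG(X_{s-})\,dL_s,\qquad t\ge0,
\end{equation}
under the following assumptions, in which $\alpha\in(0,2)$.

\medskip
\textbf{S}. \emph{$L$ is strictly $\alpha$-stable and nondegenerate:
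$\psi(r\xi)=r^\alpha\psi(\xi)$ and $\Re\psi(\xi)>0$ for all $r>0$, $\xi\ne0$.}

\textbf{M}$(K)$. \emph{The vector $b$ and the $d\times d$ matrix $G$ are Borel
functions on $\R^d$ with $|b|,|G|,|G^{-1}|\le K$, and $b=0$ if $\alpha\le1$.}
\medskip

No continuity of the coefficients is required. The L\'evy measure may be
singular, as it is when $L$ has independent coordinates. The process $L$ is
symmetric exactly when $\psi$ is real. With $\pi_n(s)=\lfloor ns\rfloor/n$,
the Euler approximation of \eqref{sde} is
\begin{equation}\label{euler}
X^n_t=x_0+\int_0^tb(X^n_{\pi_n(s)})\,ds+\int_0^tG(X^n_{\pi_n(s)})\,dL_s .
\end{equation}
It is well defined for all Borel coefficients. We ask whether nondegeneracy
alone forces \eqref{sde} to determine a process and \eqref{euler} to converge
to it.

In \cite{MX}, Mikulevi\v cius and Xu constructed the strong solution of
\eqref{sde} as the $L_p$-limit of \eqref{euler}, with a rate. They took
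$\alpha\in[1,2)$, a L\'evy measure $\rho(y)|y|^{-d-\alpha}dy$ with a positive,
homogeneous, H\"older $\rho$, a Lipschitz $G$, and a $\beta$-H\"older $b$ with
$\beta>1-\alpha/2$. Strong well-posedness was extended to all $\alpha$ and to
singular L\'evy measures in \cite{CZZ}, and better rates for additive noise
were found in \cite{BDG}. Uniqueness in law is known under various continuity
assumptions on the jump coefficient; see, for instance, \cite{Ko,BC}. These
results, like the recent Sobolev theory in \cite{Ry}, are obtained by freezing
the coefficient. For measurable $G$ there is a one-dimensional theory
\cite{Z,Kur,Kue}. The Aleksandrov type estimates of \cite{GS,Ki} allow
measurable coefficients, but for the special kernels
$y^TA(x)y\,|y|^{-d-\alpha-2}$, which can be reduced to second order operators.

For Brownian noise the uniqueness question has a classical answer. Krylov
\cite{Kr} proved uniqueness in law for measurable coefficients in the plane,
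and Nadirashvili \cite{N} disproved it for $d\ge3$; see also Safonov
\cite{Sa}. For $\alpha<2$ and $d\ge2$ we know of no earlier answer, even when
$L$ is rotation invariant. Here the question is settled for every $L$
satisfying \textbf{S}.

The first statement concerns the plane. Convergence in law always refers to
the Skorokhod space over $[0,\infty)$.

\begin{proposition}\label{main1}
Let $d=2$, $\alpha\in(0,2)$, let \textbf{S} and \textbf{M}$(K)$ hold, and let
$L$ be symmetric. Then for every $x_0$ equation \eqref{sde} has a weak
solution $X$, this solution is unique in law, and $X^n\to X$ in law.
\end{proposition}

Neither the dimension nor the symmetry can be relaxed.

\begin{proposition}\label{main2}
Let $\alpha\in(0,2)$ and let \textbf{S} hold. Assume that $d\ge3$, or that
$d=2$ and $L$ is not symmetric. Then there are $K$ and $G$ satisfying
\textbf{M}$(K)$ with $b=0$ such that, for every $x_0\in\R^d$,

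(i) equation \eqref{sde} has two weak solutions with different laws;

(ii) each of them is the limit in law of a subsequence of $X^n$.

The function $G$ is periodic, takes finitely many values, and is locally
constant outside a closed set of measure zero.
\end{proposition}

Together the two statements give a complete classification.

\begin{corollary}\label{cor1}
Let $d\ge2$, $\alpha\in(0,2)$, and let \textbf{S} hold. The following are
equivalent.

(i) Uniqueness in law holds for \eqref{sde} for all $K$, all $x_0$, and all
$b,G$ satisfying \textbf{M}$(K)$.

(ii) The approximations \eqref{euler} converge in law for all such data.

(iii) $d=2$ and $L$ is symmetric.
\end{corollary}

In the plane we can also say exactly when the construction of \cite{MX}
succeeds.

\begin{corollary}\label{cor2}
Under the assumptions of Proposition \ref{main1}, $X^n$ converges in
probability, locally uniformly in time, if and only if \eqref{sde} has a
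strong solution $X$. In that case $\E\sup_{t\le T}|X^n_t-X_t|^p\to0$ for all
$T>0$ and $p\in(0,\alpha)$.
\end{corollary}

\begin{remark}
(a) Proposition \ref{main1} also holds for $d=1$, as one sees by adding an
independent coordinate.

(b) The restriction on the drift in \textbf{M}$(K)$ is needed. For $\alpha<1$
see \cite{TTW}. For $\alpha=1$, apply Proposition \ref{main2} to
$L_t+\gamma t$, with $L$ symmetric and $\gamma\ne0$.

(c) The proof of Proposition \ref{main2} applies without change to $\alpha=2$,
$d\ge3$. It then recovers the nonuniqueness theorem of \cite{N} and adds the
divergence of the Euler scheme.
\end{remark}

Proposition \ref{main1} rests on one observation. A symmetric stable operator
in the plane is a series in powers of the Beurling transform, and the leading
coefficient of this series exceeds the sum of the absolute values of all the
others. The operator is therefore invertible on $L_2$, in the sense of
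Proposition \ref{solv}, however large $K$ is. For differential operators, where
the series is finite, this is the classical argument of Bojarski \cite{Bo} and
Talenti \cite{Ta}. The idea behind Proposition \ref{main2}, to iterate periodic
structures on widely separated scales, comes from \cite{N,Sa}, and our test
fields are related to the laminates of \cite{AFS}. The planar counterexample
has no Brownian counterpart. It uses analytic functions to amplify an
arbitrarily small asymmetry of the noise.

Section 2 contains the analytic results, the estimates of occupation measures,
and the periodic patterns. The statements above are proved in Section 3.
General facts about stochastic integrals and their limits are gathered in the
Appendix.

\section{Notation and Auxiliary Results}

\subsection{Notation}

We write $\|\cdot\|_p$ for the norm of $L_p$, $H^s$ for the $L_2$-Sobolev
space, and $\Lambda=(-\Delta)^{\alpha/2}$. The Lebesgue measure of a set $U$ is
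$|U|$, and $B_r(x)$ is an open ball, $B_r=B_r(0)$. Matrices carry the operator
norm. The letters $C,c$ stand for positive constants that may change from line
to line. In the plane we use the norm
\[
\|f\|_*=\|f\|_2+\|f\|_{4/\alpha}.
\]

An \emph{It\^o process} is a process
$X_t=X_0+\int_0^tb_s\,ds+\int_0^tG_s\,dL_s$, on any filtered space carrying a
copy of $L$, whose predictable coefficients obey the bounds of
\textbf{M}$(K)$. Solutions of \eqref{sde} and \eqref{euler} are It\^o
processes. The class of It\^o processes with $b_s=0$ is denoted by
$\mathcal X_K$. For a bounded measurable process $Z$ we put
\[
\M[Z_t]=\E\int_0^\infty e^{-t}Z_t\,dt .
\]

Functions on $\T^d=\R^d/\mathbf Z^d$ are identified with periodic functions.
A \emph{box} is a product of half-open arcs, the whole circle being allowed. A
function on $\T^d$ is \emph{piecewise continuous} if it is uniformly
continuous on each box of some finite partition. A \emph{profile} is a uniform
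limit of linear combinations of the functions $e^{2\pi\ii lt}$, $l\ge1$, on
$\T$. When $L$ is symmetric we allow all $l\neq0$, so that every continuous
function with mean zero is then a profile.

For a matrix $A$ and $h\in\mathbf C^d$ let
\[
z_j(A)=\psi(A^Te_j),\qquad\langle h,A\rangle=\Re\sum_{j=1}^dh_jz_j(A).
\]
Then $\langle h,sA\rangle=s^\alpha\langle h,A\rangle$ for $s>0$. If
$|A|,|A^{-1}|\le K$, then $c\le\Re z_j(A)\le|z_j(A)|\le C$.

\subsection{Auxiliary Results}

\subsubsection{Kolmogorov equations in the plane}

Here $d=2$, and $\R^2$ is identified with $\mathbf C$. For a unit vector
$\theta$, let $D_\theta$ be the operator with symbol $-|\theta\cdot\xi|^\alpha$.
On $C_b^2$ it is given, with a constant $c_\alpha>0$, by
\begin{equation}\label{Dint}
D_\theta u(x)=c_\alpha\int_0^\infty
[u(x+r\theta)+u(x-r\theta)-2u(x)]\frac{dr}{r^{1+\alpha}} .
\end{equation}
Fix $\kappa\in(0,1)$. Let $\mathcal P_\kappa$ be the convex set of pairs
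$(\sigma,\beta)$ in which $\beta\in\R^2$, $|\beta|\le1/\kappa$, $\beta=0$ if
$\alpha\le1$, and $\sigma$ is a probability measure on the unit circle with
\begin{equation}\label{nd}
\int(\theta\cdot e)^2\sigma(d\theta)\ge\kappa/2\quad\text{for all }|e|=1 .
\end{equation}
Since $2(\theta\cdot e)^2=1+\Re(\theta^2\bar e^2)$, condition \eqref{nd} says
that $|\int\theta^2\sigma(d\theta)|\le1-\kappa$. A \emph{$\kappa$-operator} is
an operator
\[
\A u(x)=\int D_\theta u(x)\,\sigma_x(d\theta)+\beta(x)\cdot\nabla u(x),
\]
where $(\sigma_x,\beta(x))\in\mathcal P_\kappa$ is Borel in $x$. Unless stated
otherwise, constants in this part depend only on $\alpha$ and $\kappa$.

\begin{lemma}\label{four}
The coefficients in $|\cos t|^\alpha=\sum_{k\in\mathbf Z}a_ke^{2\ii kt}$
satisfy $a_1=a_{-1}\ne0$ and $\sum_{k\ne0}|a_k|=a_0$.
\end{lemma}

\begin{proof}
Because $0<\alpha/2<1$, the binomial series gives
\[
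|\sin t|^\alpha=(1-\cos^2t)^{\alpha/2}=1-\sum_{n\ge1}p_n\cos^{2n}t,
\qquad p_n>0,\quad\sum_np_n=1 .
\]
Also $\cos^{2n}t=4^{-n}\sum_{|k|\le n}\binom{2n}{n+k}e^{2\ii kt}$. Hence the
expansion of $|\sin t|^\alpha$ in the functions $e^{2\ii kt}$ converges
absolutely, and its coefficients with $k\ne0$ are negative. The sum of all its
coefficients is $|\sin0|^\alpha=0$. A shift of $t$ by $\pi/2$ multiplies the
$k$th coefficient by $(-1)^k$.
\end{proof}

Let $\mathcal B$ be the unitary operator on $L_2$ with symbol $(\xi/|\xi|)^2$.
By Lemma \ref{four},
\begin{equation}\label{series}
D_\theta u=-\sum_{k\in\mathbf Z}a_k\bar\theta^{2k}\mathcal B^k\Lambda u .
\end{equation}
For $u\in H^\alpha$ we have $\sum_k|a_k||\mathcal B^k\Lambda u|\in L_2$. So
\eqref{series} defines a version of $D_\theta u(x)$ that is continuous in
$\theta$ for a.e. $x$, and with this version $\A:H^\alpha\to L_2$ is bounded.
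An inequality between such versions that holds a.e. for each $\theta$ holds
a.e. for all $\theta$ simultaneously. We extend $\A$ to $H^\alpha+\R$ by
$\A1=0$.

\begin{proposition}\label{solv}
There are $\lambda_0\ge1$ and $C$, with $\lambda_0=1$ if $\alpha\le1$, such
that for every $\kappa$-operator $\A$ and every $\lambda\ge\lambda_0$ the map
$\lambda-\A:H^\alpha\to L_2$ is bijective. Its inverse $R_\lambda$ satisfies
\[
\|R_\lambda f\|_{H^\alpha}\le C\|f\|_2 .
\]
\end{proposition}

\begin{proof}
Put $s_k(x)=\int\bar\theta^{2k}\sigma_x(d\theta)$. Then $|s_k|\le1$ and
$|s_{\pm1}|\le1-\kappa$. With $v=(\lambda+a_0\Lambda)u$, formula
\eqref{series} gives
\[
(\lambda-\A)u=v+Sv,\qquad
Sv=\sum_{k\ne0}a_ks_k\mathcal B^k\Lambda u-\beta\cdot\nabla u .
\]
We have $\|\Lambda u\|_2\le\|v\|_2/a_0$ and, if $\alpha>1$,
$\|\nabla u\|_2\le C\lambda^{1/\alpha-1}\|v\|_2$. By Lemma \ref{four},
\[
\|S\|_{L_2\to L_2}\le1-2\kappa|a_1|/a_0+C\lambda^{1/\alpha-1}1_{\alpha>1}
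\le1-\kappa|a_1|/a_0
\]
for $\lambda\ge\lambda_0$. Thus $I+S$ is inverted by a Neumann series.
\end{proof}

For $\alpha>1$, functions in $H^\alpha$ are bounded and continuous. The next
three lemmas obtain these properties of $R_\lambda f$ for $\alpha\le1$. In that
range $H^\alpha+\R$ is stable under composition with Lipschitz functions.

\begin{lemma}\label{pos}
Let $\alpha\le1$ and let $\A$ be a $\kappa$-operator.

(i) If $\lambda\ge1$ and $0\le f\in L_2$, then $R_\lambda f\ge0$.

(ii) If $w\in H^\alpha+\R$, then $\A w^+\ge1_{w>0}\A w$ a.e.
\end{lemma}

\begin{proof}
(i) We may assume $f\in C_c^\infty$. Mollifying $\sigma_x$ in $x$ gives
$\kappa$-operators $\A^\eps$. For fixed $\eps$, each derivative of the
functions $s_k$ is bounded uniformly in $k$. By the Leibniz rule, the operator
$S$ is then a strict contraction of $H^4$ in the norm
$\sum_{|\gamma|\le4}\eta^{|\gamma|}\|\partial^\gamma v\|_2$ if $\eta$ is
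small. Hence $u=R^\eps_\lambda f$ lies in $H^4$, so it is of class $C_b^2$ and
vanishes at infinity. At a negative minimum of $u$, \eqref{Dint} would give
$\lambda u-\A^\eps u<0$. Therefore $u\ge0$. Finally,
\[
R^\eps_\lambda f-R_\lambda f=R^\eps_\lambda(\A^\eps-\A)R_\lambda f\to0
\]
in $H^\alpha$, by Proposition \ref{solv} and dominated convergence in
\eqref{series}.

(ii) Let $\Phi$ be smooth and convex with bounded first and second
derivatives. For the mollifications of $w$, \eqref{Dint} gives
$D_\theta\Phi(w)\ge\Phi'(w)D_\theta w$. The inequality persists, in the sense
of distributions, when the mollification is removed. It persists again when
$\Phi(r)\to r^+$ uniformly and $\Phi'\to1_{(0,\infty)}$ boundedly and
pointwise. Both sides are then in $L_2$, and we integrate against $\sigma_x$.
\end{proof}

\begin{lemma}\label{bdd}
For all $\alpha\in(0,2)$, every $\kappa$-operator and $\lambda\ge\lambda_0$,
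we have $\|R_\lambda f\|_\infty\le C\|f\|_*$.
\end{lemma}

\begin{proof}
Only $\alpha\le1$ needs an argument, and we use Stampacchia's truncations. We
may assume $f\ge0$ and $\|f\|_*=1$. Let $u=R_\lambda f$ and
$\phi(k)=|\{u>k\}|$, so that $\phi(1)\le C$. For $k>0$, Lemma \ref{pos} gives
first $(\lambda-\A)(u-k)^+\le f1_{u>k}$ and then
\[
0\le(u-k)^+\le R_\lambda(f1_{u>k}).
\]
Let $1/q=1/2-\alpha/3$, so that $H^\alpha\subset L_q$. By Proposition
\ref{solv} and H\"older's inequality, for $k'>k$,
\[
(k'-k)\phi(k')^{1/q}\le C\|f1_{u>k}\|_2\le C\phi(k)^{1/2-\alpha/4}.
\]
Since $q(1/2-\alpha/4)>1$, Lemma \ref{stamp} yields $u\le C$.
\end{proof}

\begin{lemma}\label{cont}
For all $\alpha\in(0,2)$, every $\kappa$-operator, $\lambda\ge\lambda_0$ and
$f\in L_2\cap L_\infty$, the function $R_\lambda f$ has a continuous version.
\end{lemma}

\begin{proof}
Again let $\alpha\le1$.

\emph{Spreading of positivity.} We claim that there are $1/2<\rho<\rho'<1$ and
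$c_1\in(0,1)$ such that, for every $\kappa$-operator and every nonnegative
$v\in H^\alpha+\R$,
\begin{equation}\label{spread}
\A v\le c_1\text{ in }B_1,\quad|\{v<1\}\cap B_\rho|\le c_1|B_\rho|
\quad\Longrightarrow\quad v\ge c_1\text{ in }B_{\rho'} .
\end{equation}
Take a smooth $\varphi$ with $0<\varphi\le1$ in $B_1$ and $\varphi=0$
elsewhere. The function $D_\theta\varphi(x)$ is jointly continuous. For $|x|=1$
it is nonnegative, and it is positive unless $\theta\perp x$. By \eqref{nd},
$\sigma\{\theta:(\theta\cdot x)^2\ge\kappa/4\}\ge\kappa/4$ for such $x$. Hence
there are $c>0$ and $\rho\in(1/2,1)$ such that $\varphi-\A\varphi\le-c$ in
$B_1\setminus B_\rho$ for all $\kappa$-operators. Let $w=(\varphi-v)^+$, which
lies in $H^\alpha$. If $c_1\le c$, Lemma \ref{pos}(ii) gives
\[
(1-\A)w\le1_{w>0}(\varphi-\A\varphi+\A v)\le C1_{\{v<1\}\cap B_\rho}.
\]
Lemmas \ref{pos}(i) and \ref{bdd} imply $v\ge\varphi-Cc_1^{\alpha/4}$. This
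proves \eqref{spread} with $\rho'=(1+\rho)/2$ and $c_1$ small.

\emph{A bound at small scales.} Let $u\in H^\alpha+\R$ be such that $u$ and
$\A u$ are bounded. This holds for $R_\lambda f$. Constants may now depend on
$u$. For $r\le1$ put $u_r(x)=u(rx)$, and let $\A_r$ be the $\kappa$-operator
with kernel $\sigma_{rx}$. Then $\A_ru_r(x)=r^\alpha(\A u)(rx)$. We claim that
\begin{equation}\label{transl}
\|u_r(\cdot+y)-u_r\|_{L_2(B_1)}\le C|y|^\alpha,\qquad|y|\le1,\ r\le1 .
\end{equation}
For $\alpha=1$ this follows from $\|\nabla u_r\|_2=\|\nabla u\|_2$. For
$\alpha<1$ take $\chi\in C_c^\infty$ equal to $1$ on $B_2$. By \eqref{Dint}
and mollification,
\[
|D_\theta(\chi u_r)-\chi D_\theta u_r|(x)\le
c_\alpha\|u\|_\infty\int_\R\frac{|\chi(x+t\theta)-\chi(x)|}{|t|^{1+\alpha}}dt
\le\frac{C}{(1+|x|)^{1+\alpha}} .
\]
So $(1-\A_r)(\chi u_r)$ is bounded in $L_2(\R^2)$. By Proposition \ref{solv},
$\chi u_r$ is bounded in $H^\alpha$, which gives \eqref{transl}.

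\emph{Continuity.} It suffices to show that the essential upper and lower
limits of $u$ agree at every point. Suppose that they differ at $0$. After
replacing $u$ by an affine function of $u$, we may assume that they equal $2$
and $-2$, and that $u_r\ge0$ on at least half of $B_1$ along a sequence
$r\to0$. Average the square of \eqref{transl} over $y\in B_s$ and keep only the
points of $B_1$ where $u_r\ge0$. This gives $x_r\in B_1$ with
\[
|\{u_r<-1\}\cap B_s(x_r)|\le Cs^{2\alpha}|B_s| .
\]
Fix $s\in(0,1)$ with $Cs^{2\alpha}\le c_1$, and let $J$ be the least integer
with $s(\rho'/\rho)^J\ge2$. Take $0<\eps<c_1^J$ and put $v=(u+2+\eps)^+$.

The function $v-(u+2+\eps)$ is bounded and vanishes near $0$. So $\A v$ is
bounded near $0$, and $\A_rv_r\to0$ in $L_\infty(B_5)$. For small $r$ in our
sequence we can therefore apply \eqref{spread}, translated and rescaled, $J$
times in succession. At step $j=0,\dots,J-1$ it is applied to $c_1^{-j}v_r$,
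with the disc of centre $x_r$ and radius $s(\rho'/\rho)^j$ in the role of
$B_\rho$. We obtain $v_r\ge c_1^J$ in $B_2(x_r)\supset B_1$. Thus
$u\ge-2-\eps+c_1^J$ near $0$, which is impossible since the lower limit is
$-2$.
\end{proof}

\subsubsection{Some estimates of occupation measures}

The first estimate is planar. Its proof regularizes the forward equation in a
standard way; see, for instance, \cite{Fi}.

\begin{lemma}\label{occ}
Let $Y$ be an adapted c\`adl\`ag process in $\R^2$. Let
$(\sigma_t,\beta_t)\in\mathcal P_\kappa$ and $m_t\in[\kappa,1/\kappa]$ be
progressively measurable, and put
$\A_t=\int D_\theta\,\sigma_t(d\theta)+\beta_t\cdot\nabla$. Assume that
$g(Y_t)-\int_0^tm_s\A_sg(Y_s)ds$ is a martingale for all $g\in C_b^2$. For
$\lambda\ge\lambda_0$ define
\[
\mu(f)=\E\int_0^\infty m_te^{-\lambda\int_0^tm_sds}f(Y_t)\,dt .
\]
Then $\mu(f)\le C\|f\|_*$ for all Borel $f\ge0$, with $C=C(\alpha,\kappa)$. If
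$Y_0$ has a bounded density, then $\mu$ has a density in $L_2$.
\end{lemma}

\begin{proof}
Let $\phi_\eps$ be the Gaussian mollifier. The function
$\mu_\eps=\mu*\phi_\eps$ is positive and lies in $L_2$. For each $x$, average
$(\sigma_t,\beta_t)$ with respect to the probability measure
\[
\mu_\eps(x)^{-1}\phi_\eps(x-Y_t)\,m_te^{-\lambda\int_0^tm_sds}\,dt\,d\Pb .
\]
The averages lie in $\mathcal P_\kappa$ and define a $\kappa$-operator
$\A^\eps$. For a Schwartz function $g$, the martingale property applied to
$g*\phi_\eps$ gives
\[
\int(\lambda g-\A^\eps g)\,\mu_\eps\,dx=\E(g*\phi_\eps)(Y_0).
\]
Both sides are continuous in $g\in H^\alpha$, so we may take
$g=R^\eps_\lambda f$ with $f\in C_c$. By Lemma \ref{bdd}, the right side is at
most $C\|f\|_*$. If $Y_0$ has a bounded density $p_0$, then by Proposition
\ref{solv} it is also at most $C\|p_0\|_2\|f\|_2$. Let $\eps\to0$. The
resulting bounds on $\mu(f)$ extend from $C_c$ to Borel functions by
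regularity of $\mu$.
\end{proof}

The second estimate holds in every dimension and for every $L$ satisfying
\textbf{S}. We write $X^{(j)}$ for the $j$th coordinate of $X$.

\begin{lemma}\label{avg}
Let $1\le j\le d$, let $\chi$ be piecewise continuous, and let $F$ be a
profile. The following limits are uniform in $X\in\mathcal X_K$.

(i) $\M[1_I(X^{(j)}_t)]\to0$ as the length of the arc $I\subset\T$ tends to
$0$.

(ii) $\M[\chi(X_t)F(NX^{(j)}_t)z_j(G_t)]\to0$ as the integer $N\to\infty$.

(iii) $\M|\chi(X_t)-\chi(X_{\pi_n(t)})|\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
By It\^o's formula,
$\M[(1+\psi(G_t^T\xi))e^{\ii\xi\cdot X_t}]=\E e^{\ii\xi\cdot X_0}$. Hence
\begin{equation}\label{char}
\big|\M[\psi(G_t^T\xi)e^{\ii\xi\cdot X_t}]\big|\le2,\qquad\xi\in\R^d .
\end{equation}

(i) The complex measures $f\mapsto\M[f(X^{(j)}_t)z_j(G_t)]$ on $\T$ have
uniformly bounded variation, and $\Re z_j(G_t)\ge c$. If (i) failed, some weak
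limit $\zeta$ of these measures would satisfy $\Re\zeta(\{a\})>0$ at a point
$a$. But \eqref{char} gives $|\int e^{2\pi\ii lt}\zeta(dt)|\le2(2\pi
l)^{-\alpha}$ for $l\ge1$, and so
\[
\zeta(\{a\})=\lim_{m\to\infty}\frac1m\sum_{l=1}^m
\int e^{2\pi\ii l(t-a)}\zeta(dt)=0 .
\]

(ii) Take $\xi=2\pi(k+Nle_j)$ with $k\in\mathbf Z^d$ and $l\ge1$. By
homogeneity and continuity of $\psi$,
\[
|2\pi Nl|^{-\alpha}\psi(G_t^T\xi)\to z_j(G_t)
\]
uniformly as $N\to\infty$. If $L$ is symmetric, this also holds for $l\le-1$.
So \eqref{char} proves the claim for $\chi=e^{2\pi\ii k\cdot x}$ and
$F=e^{2\pi\ii lt}$. Uniform approximation extends it to continuous $\chi$ and
to all profiles. A piecewise continuous $\chi$ agrees with a continuous
function having the same bound outside finitely many arbitrarily thin slabs
around the faces of its partition. These slabs are negligible by (i).

(iii) By Lemma \ref{ucp}, $X_t-X_{\pi_n(t)}\to0$ in probability, uniformly over
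$\mathcal X_K$. Use the uniform continuity of $\chi$ when $X_t$ is outside the
slabs just described, and use (i) otherwise.
\end{proof}

\subsubsection{Periodic patterns}

A \emph{system of patterns} consists of a finite set of \emph{types} and the
following data for each type $\tau$.
\begin{itemize}
\item A partition of $\T^d$ into finitely many boxes with rational vertices.
Each box is either \emph{live} and labelled by a type, or \emph{terminal} and
labelled by an invertible matrix.
\item For each sign $\pm$, a vector $h^\pm_\tau\in\mathbf C^d$, a piecewise
continuous function $\ell_\tau^\pm\ge0$, and a field
$F_\tau^\pm:\T^d\to\mathbf C^d$ whose $j$th component is a profile in the
variable $y_j$.
\end{itemize}
Let $\mathcal G$ be the set of all matrices used as labels. We require the
following for every $\tau$ and both signs.
\begin{itemize}
\item[(P1)] $\langle h_\tau^\pm+F_\tau^\pm(y),A\rangle\ge0$ if $y$ lies in a
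terminal box labelled $A$.
\item[(P2)] $\langle h_\tau^\pm+F_\tau^\pm(y),A\rangle\ge
\ell^\pm_\tau(y)\langle h_{\tau'}^\pm,A\rangle$ for all $A\in\mathcal G$, if $y$
lies in a live box labelled $\tau'$.
\item[(P3)] Some terminal box, which we mark with the sign $\pm$, has a label
$A$ with $\langle h_\tau^\pm,A\rangle>0$.
\item[(P4)] $\langle h_\tau^++h_\tau^-,A\rangle<0$ for all $A\in\mathcal G$.
\item[(P5)] For some $j$ and some nondegenerate arc $J$, the slab
$\{y_j\in J\}$ meets no live box.
\end{itemize}
By Lemma \ref{avg}(ii), a rapidly oscillating field $F^\pm_\tau(Nx)$ has almost
no effect on averages. So (P1) and (P2) carry the inequality
$\langle h^\pm,G\rangle\ge0$, understood on average, from one scale to the next
larger one. By (P4), the inequalities for the two signs exclude each other.

\begin{lemma}\label{patt}
Under the assumptions of Proposition \ref{main2}, a system of patterns exists.
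\end{lemma}

\begin{proof}
All components of $h^\pm$ and $F^\pm$ that are not specified below are zero. We
write $H^\pm=h^\pm+F^\pm$.

\emph{Case 1: $L$ is symmetric and $d\ge3$.} The numbers $z_j(A)$ are positive
and can be prescribed freely by taking $A$ diagonal. The types are the
permutations $(j,l,m)$ of $(1,2,3)$. For such a type we list components in the
order $j,l,m$ and set
\[
h^+=(1,-2,-4),\qquad h^-=(-2,1,-4).
\]
Let $I=[0,1/24)$ and $\eta=1/400$. The partition is
\[
\begin{array}{ll}
y_j\notin I:&\text{a matrix $A^+$ with }z=(1,\eta,\eta),\\
y_j\in I,\ y_l\notin I:&\text{a matrix $A^-$ with }z=(\eta,1,\eta),\\
y_j,y_l\in I,\ y_m\in[0,\frac12):&\text{the type }(j,m,l),\\[1pt]
y_j,y_l\in I,\ y_m\in[\frac12,1):&\text{the type }(m,l,j).
\end{array}
\]
Then (P3), (P4) and (P5) are immediate. The step functions
\[
p=18\cdot1_I+\tfrac14\,1_{I^c},\qquad q=-54\cdot1_I+\tfrac14\,1_{I^c},\qquad
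r=-36\cdot1_{[0,\frac12)}+27\cdot1_{[\frac12,1)}
\]
have means strictly less than $1$, $-2$ and $-4$ respectively. We can
therefore choose real profiles such that, componentwise,
\[
H^+(y)\ge\big(p(y_j),q(y_l),r(y_m)\big),\qquad
H^-(y)\ge\big(q(y_j),p(y_l),r(y_m+\tfrac12)\big).
\]
On both terminal boxes $\langle H^\pm,A\rangle\ge\frac14-90\eta>0$, which is
(P1). On the first live box, with components listed in its own order $j,m,l$,
\begin{align*}
H^+&\ge(18,-36,-54)\ge18\,(1,-2,-4),\\
H^-&\ge(-54,27,18)\ge27\,(-2,1,-4).
\end{align*}
On the second live box, in the order $m,l,j$,
\begin{align*}
H^+&\ge(27,-54,18)\ge27\,(1,-2,-4),\\
H^-&\ge(-36,18,-54)\ge18\,(-2,1,-4).
\end{align*}
This is (P2), with $\ell^\pm$ taking the values $18$ and $27$.

\emph{Case 2: $L$ is not symmetric and $d\ge2$.} Recall that
$\psi(-\xi)=\overline{\psi(\xi)}$. So there are $v\in\R^d$ and
$\vartheta\in(0,\pi/2)$ with $\psi(\pm v)=e^{\pm\ii\vartheta}$. Since the unit
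sphere is connected, there is also $w$ with $\psi(w)=1$. The vectors $v,w$ are
linearly independent. Put $\omega=e^{-\ii(\pi+\vartheta)/2}$, so that
\[
\Re(\omega e^{\ii\vartheta})=\sin(\vartheta/2)=-\Re\omega .
\]
The types are $(j,l,+)$ and $(j,l,-)$ with $\{j,l\}=\{1,2\}$. For the type
$(j,l,+)$ let
\[
h^+=\omega e_j-e_l,\qquad h^-=\bar\omega e_j-e_l .
\]
We now describe the remaining data of this type. The data of $(j,l,-)$ are
obtained from them by interchanging the two signs everywhere, including in the
labels of the live boxes. The boxes and their matrices are kept.

Let $s=\vartheta/(4\pi)$ and
\[
\Phi(\zeta)=\Phi_0(\zeta)\Big(\frac{1-\zeta}{1+\zeta}\Big)^s,\qquad
\Phi_0(\zeta)=\frac{\zeta}{\zeta^2-1},\qquad|\zeta|<1 .
\]
This function is analytic, $\Phi(0)=0$, $|\Phi(\zeta)|\ge|\zeta|/4$, and
$|\arg(\Phi/\Phi_0)|\le\vartheta/8$. We evaluate it at
$\zeta=e^{-\delta+\ii t}$, where $t=2\pi y_l$ and $\delta\in(0,1/2)$. There
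\[
1/\Phi_0=-2\sinh\delta\cos t+2\ii\cosh\delta\sin t .
\]
Define $t_0\in(0,\pi/2)$ by $\tan t_0=\tanh\delta\,\cot(\vartheta/4)$. For small
$\delta$, with constants depending only on $\vartheta$, we get
\begin{align}
|\Phi|&\le C\delta^{s-1}&&\text{if }|t|\le t_0,\label{ph1}\\
\Re\Phi&\ge c\,\delta^{-s-1}&&\text{if }|t-\pi|\le t_0,\label{ph2}\\
|\arg\Phi\pm\pi/2|&\le3\vartheta/8&&\text{if }t_0\le\pm t\le\pi-t_0.\label{ph3}
\end{align}
Indeed, $|1-\zeta|$ is comparable to $\delta$ in \eqref{ph1}. In \eqref{ph2},
$|1+\zeta|$ is comparable to $\delta$ and $|\arg\Phi_0|\le\pi/2-\vartheta/4$.
In \eqref{ph3}, $|\arg\Phi_0\pm\pi/2|\le\vartheta/4$.

Let $A^\pm$ be invertible matrices with $j$th row $\pm v$ and $l$th row
$\delta^{1/\alpha}w$. Thus $z_j(A^\pm)=e^{\pm\ii\vartheta}$ and
$z_l(A^\pm)=\delta$. The partition depends only on $t$:
\[
\begin{array}{llll}
[-t_0,t_0):&A^+,&\quad[t_0,\pi-t_0):&\text{the type }(l,j,+),\\
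{}[\pi-t_0,\pi+t_0):&A^-,&\quad[\pi+t_0,2\pi-t_0):&\text{the type }(l,j,-).
\end{array}
\]
Let $F^\pm=M\Phi(\pm\zeta)e_l$, with a constant $M$ chosen below. Its $l$th
component is a profile, because $\Phi$ is analytic and vanishes at $0$.

We check (P2). By \eqref{ph3} and $|\Phi|\ge1/8$, we can fix $M=M(\vartheta)$
so large that on the first live arc
\[
|\arg H^+_l+\pi/2|\le\vartheta/2,\qquad
\ell^+:=|\Im H_l^+|/\cos(\vartheta/2)\ge1/\cos\vartheta .
\]
Then $H_l^+-\ell^+\omega$ is a nonnegative real number. For $A\in\mathcal G$ we
have $|\arg z_j(A)|,|\arg z_l(A)|\le\vartheta$. Therefore
\[
\Re(H_l^+z_l)\ge\ell^+\Re(\omega z_l),\qquad
\Re(H_j^+z_j)\ge-|z_j|\ge-\ell^+\Re z_j .
\]
The sum of these inequalities is (P2), since
$h^+_{(l,j,+)}=\omega e_l-e_j$. On the second live arc the same argument works
with $\bar\omega$ in place of $\omega$, as the label $(l,j,-)$ requires. For
the sign $-$, the substitution $\zeta\mapsto-\zeta$ interchanges the two arcs,
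and (P2) follows again.

Finally, by \eqref{ph1} and \eqref{ph2},
\begin{align*}
\langle H^\pm,A^\pm\rangle&\ge\sin(\vartheta/2)-\delta-CM\delta^s
&&\text{on the box labelled }A^\pm,\\
\langle H^\pm,A^\mp\rangle&\ge-1-\delta+cM\delta^{-s}
&&\text{on the box labelled }A^\mp .
\end{align*}
Choose $\delta$ so small that both right sides are positive, and such that
$t_0/\pi$ is rational. This gives (P1). Conditions (P3) and (P4) follow from
$\langle h^\pm,A^\pm\rangle=\sin(\vartheta/2)-\delta$ and
$h^++h^-=-2\sin(\vartheta/2)e_j-2e_l$. Condition (P5) is clear.
\end{proof}

\section{Proof of Main Results}

\subsection{Proof of Proposition \ref{main1}}

As $L$ is symmetric, $\psi(\xi)=\int|\theta\cdot\xi|^\alpha\sigma_L(d\theta)$
for a finite measure $\sigma_L$ on the unit circle. For $|A|,|A^{-1}|\le K$ put
$m(A)=\int|A\theta|^\alpha\sigma_L(d\theta)$. Let $\sigma^A$ be the image of
$m(A)^{-1}|A\theta|^\alpha\sigma_L(d\theta)$ under
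$\theta\mapsto A\theta/|A\theta|$. Then
\[
\psi(A^T\xi)=m(A)\int|\theta\cdot\xi|^\alpha\sigma^A(d\theta).
\]
By \textbf{S} and Jensen's inequality, there is $\kappa=\kappa(K,\psi)$ such
that $m(A)\in[\kappa,1/\kappa]$ and
$(\sigma^A,b/m(A))\in\mathcal P_\kappa$ for all values $A,b$ allowed by
\textbf{M}$(K)$. By It\^o's formula, Lemma \ref{occ} applies to every It\^o
process $X$. Hence
\begin{equation}\label{kry}
\E\int_0^Tf(X_t)\,dt\le C_T\|f\|_*,\qquad f\ge0,
\end{equation}
with $C_T$ depending only on $T$, $K$ and $\psi$.

\emph{Uniqueness.} Let $X$ be a weak solution, and let $\tau$ be the inverse
of $t\mapsto\int_0^tm(G(X_s))ds$. By optional stopping, $Y_t=X_{\tau_t}$ solves
the martingale problem, with test functions $C_b^2$, for the $\kappa$-operator
$\A$ given by $\sigma_x=\sigma^{G(x)}$ and $\beta=b/m(G)$. Since
$\tau_t=\int_0^tm(G(Y_s))^{-1}ds$, the law of $Y$ determines the law of $X$. So
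it suffices to prove uniqueness for this martingale problem.

Let $Y$ be any c\`adl\`ag solution of it, with an arbitrary initial law. Let
$f\in C_c$ and $\lambda\ge\lambda_0$. Let $u$ be the bounded continuous version
of $R_\lambda f$ given by Lemmas \ref{bdd} and \ref{cont}. We claim that
\begin{equation}\label{res}
\E\int_0^\infty e^{-\lambda t}f(Y_t)\,dt=\E u(Y_0).
\end{equation}

Suppose first that $Y_0$ has a bounded density. For Schwartz functions $g$,
\[
\E\int_0^\infty e^{-\lambda t}(\lambda g-\A g)(Y_t)\,dt=\E g(Y_0).
\]
By the last assertion of Lemma \ref{occ}, both sides are continuous in
$g\in H^\alpha$. Taking $g=u$ gives \eqref{res}. If $Y_0$ has an arbitrary
density $p_0$, condition on $\{p_0(Y_0)\le k\}$ and let $k\to\infty$.

In general, let $S$ be an independent exponential time with parameter
$\lambda'\ge\lambda_0$. The process $Y_{S+\cdot}$ solves the same martingale
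problem, and $Y_S$ has a density by Lemma \ref{occ}. Therefore
\[
\E\int_0^\infty e^{-\lambda t}f(Y_{S+t})\,dt=\E u(Y_S).
\]
Let $\lambda'\to\infty$. As $Y$ is right continuous and $f,u$ are bounded and
continuous, we obtain \eqref{res}.

By \eqref{res} and uniqueness of Laplace transforms, the law of $Y_0$
determines the law of each $Y_t$. Lemma \ref{ek} now gives uniqueness.

\emph{Existence and convergence.} Let $U$ be an open set, $k\ge1$, and
$s\in[\frac{k-1}n,\frac{k-1/2}n]$. Given $\mathcal F_s$, the vector
$n^{1/\alpha}(X^n_{k/n}-X^n_s)$ is distributed as $v+AL_r$, where
$|v|,|A|,|A^{-1}|\le K$ and $r\in[1/2,1]$. These laws form a tight family, and
by Fourier inversion they have uniformly bounded densities. Hence, for every
$R>0$,
\[
\Pb(X^n_{k/n}\in U\mid\mathcal F_s)\le\eps(R)+g(X^n_s),\qquad
g(x)=Cn^{2/\alpha}\big|U\cap B_{Rn^{-1/\alpha}}(x)\big|,
\]
where $\eps(R)\to0$ as $R\to\infty$. By Young's inequality,
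$\|g\|_*\le CR^2\|1_U\|_*$. Average over $s$, sum over $k\le nT$, and apply
\eqref{kry} to $X^n$. This gives
\[
\E\int_0^T1_U(X^n_{\pi_n(t)})\,dt\le\frac1n+T\eps(R)+C_TR^2\|1_U\|_* .
\]
Choosing first $T$ and then $R$ large, we see that
$\limsup_n\M[1_U(X^n_{\pi_n(t)})]\to0$ as $|U|\to0$. By Lusin's theorem, there
are open sets $U$ of arbitrarily small measure such that $b$ and $G$,
restricted to $U^c$, are continuous. By Lemma \ref{lim}, the sequence
$(X^n,L)$ is tight and all its limit points are weak solutions. So a weak
solution exists, and by uniqueness the whole sequence $X^n$ converges to it in
law. \qed

\subsection{Proof of Proposition \ref{main2}}

Fix a system of patterns from Lemma \ref{patt} and a type $\tau_*$, and write
$h^\pm_*=h^\pm_{\tau_*}$. Let $D$ be a common denominator of all the vertices,
and let $v_0>0$ be the least volume of a marked box. The construction uses an
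integer $T$, a number $s_0\in(0,1)$, and positive integers $N_0,N_1,\dots$ such
that $DN_k$ divides $N_{k+1}$. They are chosen below.

\emph{The coefficient.} At stage $0$ every $x\in\T^d$ has the type
$\tau_0(x)=\tau_*$. Suppose that $x$ has a type $\tau_k(x)$ at stage $k$, and
consider the box of the partition of $\tau_k(x)$ that contains $N_kx$. If this
box is live, its label is $\tau_{k+1}(x)$. If it is terminal with label $A$,
then $x$ is stopped and
\[
G(x)=\begin{cases}
A&\text{if $k=\nu T$, $\nu\in\mathbf Z$, and the box is marked with the sign
$(-1)^\nu$},\\
s_0A&\text{otherwise}.
\end{cases}
\]
At points that are never stopped, $G$ is a fixed element of $\mathcal G$. Let
$Q_k$ be the set of points that have a type at stage $k$. It is a finite union
of boxes. Both $Q_k$ and $\tau_k$ depend only on $N_0,\dots,N_{k-1}$.

By the divisibility condition, each stage stops at least the fraction $v_0$ of
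the remaining Lebesgue measure. So $G$ is locally constant on an open set of
full measure. For the same reason, on the set $\{\tau_k=\tau\}$ we have
$G(x)=\Gamma_{k,\tau}(N_kx)$, where $\Gamma_{k,\tau}$ is the function on $\T^d$
produced by the stages $k,k+1,\dots$ started from the type $\tau$.

Let $k=\nu T$, and let $\pm$ be the sign $(-1)^\nu$. Split $\T^d$ into the
marked box, the other points stopped during the stages $k,\dots,k+T-1$, and the
rest. By (P3),
\begin{equation}\label{mean}
\int_{\T^d}\langle h_\tau^\pm,\Gamma_{k,\tau}(y)\rangle\,dy
\ge c-Cs_0^\alpha-C(1-v_0)^T\ge0 .
\end{equation}
Here $c$ and $C$ depend only on the system of patterns, and we fix $s_0$ and
$T$ so that the last inequality holds. This fixes the finite set of possible
values of $G$, and hence $K$. By (P4), there is $\eps>0$, independent of the
$N_k$, such that
\begin{equation}\label{excl}
\langle h_*^++h_*^-,G(x)\rangle\le-11\eps\quad\text{for all }x .
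\end{equation}

\emph{A pointwise inequality.} Let $w_0^\pm=1$. Put
$w_{k+1}^\pm(x)=w_k^\pm(x)\ell^\pm_{\tau_k(x)}(N_kx)$ on $Q_{k+1}$, and
$w_{k+1}^\pm=0$ elsewhere. Define
\[
W_k^\pm(x)=w_k^\pm(x)h^\pm_{\tau_k(x)},\qquad
V_k^\pm(x)=w_k^\pm(x)F^\pm_{\tau_k(x)}(N_kx)
\]
on $Q_k$, and let both vanish elsewhere. All these functions are piecewise
continuous, and $w_k^\pm$, $W^\pm_k$ depend only on $N_0,\dots,N_{k-1}$.
Conditions (P1) and (P2) give
$\langle W_k^\pm+V_k^\pm,G\rangle\ge\langle W^\pm_{k+1},G\rangle$ at every
point. Therefore
\begin{equation}\label{tele}
\langle h_*^\pm,G(x)\rangle\ge\langle W_k^\pm(x),G(x)\rangle
-\sum_{l<k}\langle V_l^\pm(x),G(x)\rangle .
\end{equation}

\emph{Choice of the frequencies.} Suppose that $N_0,\dots,N_{k-1}$ have been
chosen. If $k=\nu T$, we first pick $n=n_\nu>\nu$ so large that, for both signs
and all $X\in\mathcal X_K$,
\begin{equation}\label{nch}
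\sum_{l<k}\M\big|\langle V_l^\pm(X_t)-V_l^\pm(X_{\pi_n(t)}),G_t\rangle\big|
\le\eps,\qquad
\sup_{x,\,|A|\le K}\frac{|\langle W_k^\pm(x),A\rangle|}{n}\le\eps .
\end{equation}
This is possible by Lemma \ref{avg}(iii). Then, for every $k$, we take $N_k$ so
large that the following three requirements are met.

First, by Lemma \ref{avg}(ii) we can require
\begin{equation}\label{Vsmall}
\big|\M\langle V_k^\pm(X_t),G_t\rangle\big|\le2^{-k}\eps,\qquad
X\in\mathcal X_K .
\end{equation}

Second, for each type $\tau$ take $j$ and $J$ from (P5). By Runge's theorem,
$1/\zeta$ is a uniform limit of polynomials on any proper closed arc of the
unit circle. So there is a profile $P_\tau$ that is as close to $1$ outside $J$
as we wish. Fix it so that $\Re(P_\tau z_j(A))\ge c>0$ outside $J$ whenever
$|A|,|A^{-1}|\le K$. Then, with $j=j(\tau)$,
\[
\sum_\tau1_{\{\tau_k=\tau\}}(X_t)\Re\big(P_\tau(N_kX_t^{(j)})z_j(G_t)\big)
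\ge c1_{Q_{k+1}}(X_t)-C1_{Q_k\setminus Q_{k+1}}(X_t),
\]
where $c,C$ do not depend on $k$. By Lemma \ref{avg}(ii) we can require
\begin{equation}\label{decay}
\M[1_{Q_{k+1}}(X_t)]\le\frac C{C+c}\M[1_{Q_k}(X_t)]+2^{-k},\qquad
X\in\mathcal X_K .
\end{equation}

Third, let $k=\nu T$ and $n=n_\nu$. Whatever $x_0$ and the later frequencies
may be, conditioning on the previous step gives
$|\E e^{\ii\xi\cdot X^n_{m/n}}|\le e^{-c|\xi|^\alpha/n}$ for $m\ge1$. So the
measure $f\mapsto\M[1_{t\ge1/n}f(X^n_{\pi_n(t)})]$ on $\T^d$ has a density
$p\ge0$ with $\|p\|_\infty+\|\nabla p\|_\infty\le C(n,K,\psi)$. For a piecewise
continuous $\chi$, splitting $\T^d$ into cubes of side $1/N$ shows that
\[
\int p(x)\chi(x)g(Nx)\,dx-\int p\chi\,dx\int g\,dy\to0\quad\text{as }N\to\infty,
\]
uniformly in all such $p$ and all Borel $g$ with a given bound. We use this
with $\chi=w_k^\pm1_{\{\tau_k=\tau\}}$ and
$g=\langle h^\pm_\tau,\Gamma_{k,\tau}\rangle$, where $\pm$ is $(-1)^\nu$. In
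view of \eqref{mean}, we can require that
\begin{equation}\label{Wpos}
\M\big[1_{t\ge1/n}\langle W_k^\pm(X^n_{\pi_n(t)}),G(X^n_{\pi_n(t)})\rangle\big]
\ge-\eps
\end{equation}
for all $x_0$ and all choices of the later frequencies. This completes the
definition of $G$.

\emph{Limit points are solutions.} Fix $x_0$. By \eqref{decay},
$\M[1_{Q_k}(X_t)]\to0$ as $k\to\infty$, uniformly over $\mathcal X_K$. Outside
$Q_k$, the function $G$ is constant on each box of a finite partition. Let $U$
be the union of $Q_k$ and thin open slabs around all faces of these boxes and
of $Q_k$. Then $U$ is open, and $G$ restricted to $U^c$ is continuous. Apply
Lemma \ref{avg}(i) and (iii) to a slightly larger finite union of boxes. We
find that $\limsup_n\M[1_U(X^n_{\pi_n(t)})]$ is arbitrarily small if $k$ is
large and the slabs are thin enough. Thus Lemma \ref{lim} applies.

\emph{Two different limits.} Let $k=\nu T$, $n=n_\nu$, and let $\pm$ be
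$(-1)^\nu$. The process $X^n$ belongs to $\mathcal X_K$, with
$G_t=G(X^n_{\pi_n(t)})$. Substitute $x=X^n_{\pi_n(t)}$ in \eqref{tele}. By
\eqref{Wpos} and the second bound in \eqref{nch}, the first term on the right
has average at least $-2\eps$. By \eqref{Vsmall} and the first bound in
\eqref{nch}, the sum has average at most $3\eps$. Hence
\[
\M\langle h_*^\pm,G(X^n_{\pi_n(t)})\rangle\ge-5\eps .
\]
Let $X^+$ be a limit point of $X^{n_\nu}$ along even $\nu$, and let $X^-$ be one
along odd $\nu$. By Lemma \ref{lim}, both are weak solutions, and
\[
\M\langle h_*^+,G(X^+_t)\rangle\ge-5\eps,\qquad
\M\langle h_*^-,G(X^-_t)\rangle\ge-5\eps .
\]
If $X^+$ and $X^-$ had the same law, the sum of these two inequalities would
contradict \eqref{excl}. \qed

\subsection{Proof of Corollaries \ref{cor1} and \ref{cor2}}

Corollary \ref{cor1} follows at once from Propositions \ref{main1} and
\ref{main2}.

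For Corollary \ref{cor2}, note that a symmetric stable process is a.s. a fixed
measurable function of its jumps, and that
$\Delta L_t=G(X_{t-})^{-1}\Delta X_t$ for every solution. So the joint law of
$(X,L)$ is unique as well. Let $X=\Psi(L)$ be a strong solution. The triples
$(X^n,X,L)$ are tight, by the argument of Lemma \ref{lim}. In any limit
$(X',X'',L')$, both $(X',L')$ and $(X'',L')$ have the law of $(\Psi(L),L)$.
Thus $X'=X''$, and $X^n-X\to0$ in probability, locally uniformly in time. For
$q<\alpha$, the $q$th moment of the running supremum is bounded uniformly over
It\^o processes started at $x_0$. This follows from Doob's inequality for the
small jumps and the bound $K\sum_{s\le T}|\Delta L_s|1_{|\Delta L_s|>1}$ for the
large ones. Convergence in $L_p$ follows for $p<\alpha$.

Conversely, a limit in probability of $X^n$ is adapted to the completed
filtration of $L$, and it solves \eqref{sde} by Lemma \ref{lim}. \qed

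\section{Appendix}

We begin with an elementary fact about integrals with respect to $L$.

\begin{lemma}\label{ucp}
Let $H^n$ be uniformly bounded predictable matrix processes, possibly on
different spaces. If $\E\int_0^T|H^n_s|ds\to0$, then
$\sup_{t\le T}|\int_0^tH^n_s\,dL_s|\to0$ in probability.
\end{lemma}

\begin{proof}
Write $L$ as the sum of a linear drift, a square integrable martingale, and the
jumps larger than $1$. The drift is immediate, and Doob's inequality handles
the martingale. For the large jumps, the compensation formula gives
$\E\sum_{s\le T}(|H^n_s||\Delta L_s|\wedge1)1_{|\Delta L_s|>1}\to0$.
\end{proof}

The next statement is a special case of Theorem 2.2 in \cite{KP}.

\begin{lemma}\label{kp}
Let $Z$ be a L\'evy process relative to a filtration to which the c\`adl\`ag
processes $Y^n$ are adapted. Let $(Y^n,Z)\to(Y,Z')$ in law, and let $\Phi$ be a
bounded continuous matrix function. Then
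\[
\Big(Y^n,Z,\int\Phi(Y^n_{s-})\,dZ_s\Big)\to
\Big(Y,Z',\int\Phi(Y_{s-})\,dZ'_s\Big)\quad\text{in law}.
\]
\end{lemma}

We identify limits of Euler approximations in the spirit of \cite{GK}.

\begin{lemma}\label{lim}
Let \textbf{S} and \textbf{M}$(K)$ hold. Then the sequence $(X^n,L)$ is tight.
Assume that for every $\eps>0$ there is an open set $U$ such that $b$ and $G$,
restricted to $U^c$, are continuous and
\[
\limsup_n\M[1_U(X^n_{\pi_n(t)})]\le\eps .
\]
Then every limit point $(X,L')$ is a weak solution of \eqref{sde}. Along the
corresponding subsequence, $\M[g(G(X^n_{\pi_n(t)}))]\to\M[g(G(X_t))]$ for every
continuous $g$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{ucp} to the integrands restricted to short stochastic
intervals, and to the integrands divided by a large constant. This verifies
the two conditions of Aldous's tightness criterion.

Let $(X^n,L)\to(X,L')$ in law along a subsequence. Independence of the
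increments of $L$ from the past passes to the limit. So $L'$ is a copy of $L$
that is a L\'evy process in the filtration generated by $(X,L')$. For a.e. $t$
we have $X^n_{\pi_n(t)}\to X_t$ in law. Since $U$ is open,
$\M[1_U(X_t)]\le\eps$. By Tietze's theorem, there are continuous $b_\eps$ and
$G_\eps$, with entries bounded by $K$, that agree with $b$ and $G$ on $U^c$.
The last assertion of the lemma holds with $G_\eps$ in place of $G$, and hence
for $G$. Put
\[
\Psi_\eps(X,L')_t=X_t-x_0-\int_0^tb_\eps(X_s)\,ds-\int_0^tG_\eps(X_{s-})\,dL'_s .
\]
By Lemma \ref{kp} with $Z_t=(t,L_t)$, we have
$\Psi_\eps(X^n,L)\to\Psi_\eps(X,L')$ in law. On the other hand,
\[
\Psi_\eps(X^n,L)_t=\int_0^t[b(X^n_{\pi_n(s)})-b_\eps(X^n_s)]\,ds
+\int_0^t[G(X^n_{\pi_n(s)})-G_\eps(X^n_{s-})]\,dL_s .
\]
The integrands are bounded. They tend to $0$ in $L_1(\Omega\times[0,T])$ when
first $n\to\infty$ and then $\eps\to0$. By Lemma \ref{ucp},
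$\Psi_\eps(X,L')\to0$ in probability as $\eps\to0$. By the same lemma and the
bound $\M[1_U(X_t)]\le\eps$, this limit also equals
$X-x_0-\int b(X_s)ds-\int G(X_{s-})dL'_s$.
\end{proof}

Two more known results were used above.

\begin{lemma}\label{ek}
(Corollary 4.4.3 in \cite{EK}) Let $\A$ map $C_b^2(\R^d)$ into the bounded
Borel functions. Assume that any two c\`adl\`ag solutions of the martingale
problem for $\A$ with the same initial law have the same one-dimensional
distributions. Then any two such solutions have the same law.
\end{lemma}

\begin{lemma}\label{stamp}
(Lemma II.B.1 in \cite{KS}) Let $\phi\ge0$ be nonincreasing on $[1,\infty)$,
and let $\phi(k')\le C(k'-k)^{-q}\phi(k)^\gamma$ for all $k'>k\ge1$, where
$q>0$ and $\gamma>1$. Then $\phi(1+a)=0$, where
$a^q=C\phi(1)^{\gamma-1}2^{q\gamma/(\gamma-1)}$.
\end{lemma}

\end{document}
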